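\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Thm]{Example}
\newtheorem{Rmk}[Thm]{Remark}

\numberwithin{equation}{section}

\def\bbz{\mathbb{Z}}
\def\bbr{\mathbb{R}}
\def\lra{\longrightarrow}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Generators of fundamental groups and Ricci curvature]
{Generators of fundamental groups under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The fundamental group of an iterated $S^1$-bundle of dimension $n$ is generated by $n$ elements. We show that, up to a logarithmic factor, this bound is a consequence of curvature alone: the fundamental group of a closed $n$-manifold of nonnegative, or almost nonnegative, Ricci curvature is generated by $(1+o(1))\,n\log_2 n$ elements. Gromov's bound for sectional curvature is exponential in $n$, and the bound of Kapovitch and Wilking for Ricci curvature is not effective. We also show that $\exp(Cn(1+D))$ generators suffice when $\Ric\ge-(n-1)$ and the diameter is at most $D$, where $C$ is an absolute constant. The proofs combine volume comparison with zero-sum sequences in finite abelian groups.
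\end{abstract}

\maketitle

\section{Introduction}

All manifolds in this paper are connected and without boundary. We write $d(\Gamma)$ for the least number of generators of a group $\Gamma$, we put $\bbz_p=\bbz/p\bbz$, and $\log$ means $\log_2$. Lee and Masuda \cite{LM} studied towers of circle bundles
\begin{equation}\label{tower}
X_n\lra X_{n-1}\lra\cdots\lra X_1\lra X_0=\{\text{a point}\}.
\end{equation}
Each stage of \eqref{tower} adds one generator to the fundamental group, so
\begin{equation}\label{model}
b_1(X_n;\bbz_p)\le d(\pi_1(X_n))\le n
\end{equation}
for every prime $p$. They showed that $b_1(X_n;\bbz_2)=n$ exactly for towers of $\bbr P^1$-bundles, and that $X_n$ is homeomorphic to an infra-nilmanifold. In fact $X_n$ is almost flat \cite{Be}. We ask how much of \eqref{model} survives when the tower is forgotten and only a lower curvature bound is kept.

For real coefficients the answer is classical. A closed $n$-manifold of nonnegative Ricci curvature has $b_1(M;\bbr)\le n$ by Bochner's theorem, and Gromov extended this to almost nonnegative Ricci curvature \cite[Chapter 5]{G4}. These arguments do not see torsion. For nonnegative \emph{sectional} curvature, Gromov's short basis argument \cite{G1} bounds $d(\pi_1(M))$ by an exponential function of $n$, while his conjecture that the torus is topologically the largest such manifold \cite{G2} suggests $b_1(M;\bbz_p)\le n$. For \emph{Ricci} curvature, a bound on $d(\pi_1(M))$ depending only on $n$ was obtained by Kapovitch and Wilking \cite{KW}. Their proof is by contradiction, through Cheeger--Colding theory, and it gives no value for the bound.

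Put
\begin{equation}\label{g}
\lambda_n=\log(16(n+1)),\qquad g(n)=(n+1)(\lambda_n+\log\lambda_n+2).
\end{equation}
Then $g(n)\le 2(n+1)\lambda_n$ for all $n$, and $g(n)=(1+o(1))\,n\log n$.

\begin{Thm}\label{main1}
Let $M$ be a complete Riemannian $n$-manifold with $\Ric\ge0$. Then every finitely generated subgroup of $\pi_1(M)$ is generated by at most $g(n)$ elements. In particular, if $M$ is closed, then
\[
d(\pi_1(M))\le (1+o(1))\,n\log n .
\]
\end{Thm}

Tori and real Bott manifolds need $n$ generators, so the bound is optimal up to the logarithmic factor. We do not know whether this factor can be removed. Finite generation has to be assumed when $M$ is not compact, by the examples of Bru\`e, Naber and Semola \cite{BNS}. The same bound $g(n)$ holds for closed manifolds of almost nonnegative Ricci curvature, a class which contains the manifolds in \eqref{tower}; see Theorem~\ref{almost}.

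We know of no earlier subexponential bound on $d(\pi_1(M))$, even for nonnegative sectional curvature. In that case the estimate $b_1(M;\bbz_2)=O(n^3)$ can be deduced from Abresch's form of Gromov's Betti number theorem \cite{Ab} together with VandeBogert's recent proof of Carlsson's conjecture at the prime $2$ \cite{VB}.

Kapovitch and Wilking also proved that $d(\pi_1(M))$ is bounded by some function of $n$ and $D$ when $\Ric\ge-(n-1)$ and $\diam M\le D$. The next theorem makes this effective. Its proof is independent of theirs and uses no limit spaces.

\begin{Thm}\label{main2}
There is an effectively computable absolute constant $C$ such that every closed Riemannian $n$-manifold $M$ with $\Ric\ge-(n-1)$ and $\diam M\le D$ satisfies
\[
d(\pi_1(M))\le \exp\big(Cn(1+D)\big).
\]
\end{Thm}

Exponential growth in $D$ cannot be avoided, as hyperbolic surfaces of large genus and logarithmic diameter show.

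Both theorems rest on one inequality. In its simplest form it says that if $\bbz_p^k$ ($k\ge1$) acts effectively by isometries on a closed $n$-manifold with $\Ric\ge0$, then
\[
p^k\le (kp)^{n+1}.
\]
To see why, cut a minimal geodesic into $kp$ equal pieces. If each piece could be shortened in the quotient, then the group elements responsible for some of these shortcuts would add up to zero, and the geodesic would not be minimal. So one of the pieces remains minimal in the quotient. Only a fraction $p^{-k}$ of all pairs of points are joined by such a piece, and volume comparison turns this into the inequality.

Replacing pieces of a geodesic by shortcuts from the base is the idea of Ivanov's bound for the diameter of a finite cover \cite{Iv}. Integrating over geodesics by volume comparison is familiar from the segment inequality \cite{CC} and the measure contraction property \cite{Oh}. What we add is their combination with a zero-sum theorem. The passage from elementary abelian groups to arbitrary groups uses known results on the generation of finite groups, which depend on the classification of finite simple groups. The bounds for $b_1(M;\bbz_p)$ in Theorem~\ref{betti} do not.

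Section~\ref{sect2} contains three lemmas on minimal geodesics. In Section~\ref{sect3} we derive the basic inequality and apply it to first Betti numbers. Theorem~\ref{main1} is proved in Section~\ref{sect4} and Theorem~\ref{main2} in Section~\ref{sect5}.

\section{Minimal geodesics}\label{sect2}

Throughout this section and the next, $X$ is a complete Riemannian $n$-manifold with
\[
\Ric\ge-(n-1)\kappa^2,\qquad \kappa\ge0,
\]
and $\mu$ is the product measure on $X\times X$. Let $\Omega\subset X\times X$ be the set of pairs $(x,y)$ such that $y$ is not in the cut locus of $x$. It is open, symmetric and of full measure. For $(x,y)\in\Omega$, let $\gamma_{xy}\colon[0,1]\to X$ be the unique minimal geodesic from $x$ to $y$.

Fix $x$ and $0<t\le 1$. The map $y\mapsto\gamma_{xy}(t)$ is smooth and injective on the complement of the cut locus of $x$. By Bishop's comparison theorem, its Jacobian at a point with $\dist(x,y)=r>0$ is at least
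\begin{equation}\label{jacobian}
t\left(\frac{\sinh\kappa tr}{\sinh\kappa r}\right)^{n-1}\ \ge\ t^n e^{-(n-1)\kappa(1-t)r},
\end{equation}
where the left hand side is read as $t^n$ if $\kappa=0$. The inequality in \eqref{jacobian} follows from the concavity of $u\mapsto1-e^{-2u}$. In particular,
\begin{equation}\label{BG}
\frac{\vol B(x,r')}{\vol B(x,r)}\le \Big(\frac{r'}{r}\Big)^n e^{(n-1)\kappa(r'-r)}\qquad\text{for $0<r\le r'$.}
\end{equation}

\begin{Lemma}\label{contraction}
For $0\le a<b\le1$ put $\Phi_{a,b}(x,y)=(\gamma_{xy}(a),\gamma_{xy}(b))$. If $A\subset\Omega$ is a Borel set on which $\dist(x,y)\le\ell$, then
\[
\mu(\Phi_{a,b}(A))\ge (b-a)^n e^{-(n-1)\kappa\ell}\,\mu(A).
\]
\end{Lemma}

\begin{proof}
The map $\Phi_{a,b}$ is the composition of
\[
(x,y)\mapsto(x,\gamma_{xy}(b))\qquad\text{and}\qquad (x,z)\mapsto\Big(\gamma_{zx}\Big(\frac{b-a}{b}\Big),z\Big).
\]
Both are injective smooth maps from $\Omega$ to $\Omega$ which fix one coordinate. By \eqref{jacobian}, the first has Jacobian at least $b^ne^{-(n-1)\kappa(1-b)\ell}$ on $A$. On the image of $A$ we have $\dist(x,z)\le b\ell$, so there the second has Jacobian at least $((b-a)/b)^ne^{-(n-1)\kappa a\ell}$. Multiplying the two bounds proves the lemma.
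\end{proof}

For a finite group $G$ of isometries of $X$, put
\[
E_G=\{(x,y)\in X\times X\mid \dist(x,y)\le\dist(x,gy)\text{ for all }g\in G\}.
\]
These are the pairs whose distance does not drop in $X/G$. We do not assume that $G$ acts freely.

\begin{Lemma}\label{domain}
If $U\subset X$ is a $G$-invariant Borel set of finite volume, then
\[
\mu\big(E_G\cap(U\times U)\big)=\frac{(\vol U)^2}{|G|}.
\]
\end{Lemma}

\begin{proof}
The fixed point set of a nontrivial isometry has measure zero, so for almost every $x$ the points $g^{-1}x$ $(g\in G)$ are distinct. The set of points equidistant from two distinct points also has measure zero. Indeed, away from the two points and their cut loci, the difference of the two distance functions has nonzero gradient on this set. Hence, for almost every $(x,y)$, the numbers $\dist(x,gy)=\dist(g^{-1}x,y)$ are distinct, and there is exactly one $g\in G$ with $(x,gy)\in E_G$. Since $G$ preserves $U$ and the volume, the lemma follows.
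\end{proof}

The next lemma is the point where the group structure enters.

\begin{Lemma}\label{shortcut}
Let $K$ be a normal subgroup of $G$ with $G/K\cong\bbz_p^k$, where $p$ is a prime. Let $(x,y)\in E_K\cap\Omega$, let $m\ge 1$, and put $z_i=\gamma_{xy}(i/m)$. Then $(z_{i-1},z_i)\in E_G$ for all but at most $k(p-1)$ of the indices $i=1,\dots,m$.
\end{Lemma}

\begin{proof}
Any sequence $(v_i)$ of more than $k(p-1)$ elements of $\bbz_p^k$ has a nonempty subsequence with sum zero \cite{Ol}. For the $k$ equations $\sum_i t_i^{p-1}v_i=0$ have a nonzero solution $(t_i)$ over $\bbz_p$ by Chevalley's theorem, and we may take the indices with $t_i\ne0$.

Call $i$ \emph{bad} if $(z_{i-1},z_i)\notin E_G$. For each bad $i$ choose $g_i\in G$ with
\[
\dist(z_{i-1},g_iz_i)<\dist(z_{i-1},z_i).
\]
Suppose that there are more than $k(p-1)$ bad indices. Then there is a nonempty set $I$ of bad indices such that the images of the $g_i$ $(i\in I)$ in $G/K$ add up to zero. Put $h_0=1$ and
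\[
h_i=\begin{cases}h_{i-1}g_i&\text{if $i\in I$},\\ h_{i-1}&\text{if $i\notin I$}.\end{cases}
\]
Then $h_m\in K$. The distance between $h_{i-1}z_{i-1}$ and $h_iz_i$ equals $\dist(z_{i-1},z_i)$ for $i\notin I$ and is strictly smaller for $i\in I$. Therefore
\[
\dist(x,h_my)\le\sum_{i=1}^m\dist(h_{i-1}z_{i-1},h_iz_i)<\sum_{i=1}^m\dist(z_{i-1},z_i)=\dist(x,y).
\]
This contradicts $(x,y)\in E_K$.
\end{proof}

\section{First Betti numbers}\label{sect3}

We can now prove the basic inequality.

\begin{Prop}\label{basic}
Let $G$ be a finite group of isometries of $X$ which has $\bbz_p^k$ as a quotient. Let $o\in X$ and $\rho>0$ satisfy $\dist(o,go)\le\rho$ for all $g\in G$. Then, for every integer $m>k(p-1)$,
\begin{equation}\label{basic ineq}
p^k\le 7^n e^{32n\kappa\rho}\,\frac{m^{n+1}}{m-k(p-1)}.
\end{equation}
If $X$ is closed and $\kappa=0$, the factor $7^n$ can be omitted.
\end{Prop}

\begin{proof}
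Let $K$ be the kernel of the map onto $\bbz_p^k$, and consider the $G$-invariant sets
\[
U=G\cdot B(o,6\rho)\subset B(o,7\rho),\qquad U'=G\cdot B(o,14\rho)\subset B(o,15\rho).
\]
A minimal geodesic between two points of $U$ has length at most $14\rho$. Each of its points is within $7\rho$ of an end point, so it lies in $U'$.

Put $A=E_K\cap\Omega\cap(U\times U)$. For $i=1,\dots,m$, let $A_i$ be the set of pairs in $A$ which $\Phi_{(i-1)/m,\,i/m}$ sends into $E_G$. By Lemma~\ref{shortcut}, every pair in $A$ belongs to at least $m-k(p-1)$ of the sets $A_i$. Together with Lemma~\ref{domain} for $K$, this gives
\[
\sum_{i=1}^m\mu(A_i)\ge\big(m-k(p-1)\big)\frac{(\vol U)^2}{|K|}.
\]
On the other hand, the image of $A_i$ lies in $E_G\cap(U'\times U')$. By Lemma~\ref{contraction} and Lemma~\ref{domain} for $G$,
\[
\mu(A_i)\le m^ne^{14(n-1)\kappa\rho}\,\frac{(\vol U')^2}{|G|}.
\]
Comparing the two estimates, we obtain
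\[
p^k=\frac{|G|}{|K|}\le\frac{m^{n+1}}{m-k(p-1)}\,e^{14(n-1)\kappa\rho}\left(\frac{\vol U'}{\vol U}\right)^2.
\]
By \eqref{BG}, $\vol U'/\vol U\le(5/2)^ne^{9(n-1)\kappa\rho}$, and \eqref{basic ineq} follows. If $X$ is closed and $\kappa=0$, we take $\rho$ so large that $U=U'=X$.
\end{proof}

\begin{Cor}\label{rank}
In the situation of Proposition~\ref{basic}, the following hold.
\begin{enumerate}
\item[$(1)$] $k\le 2(n+1)(\lambda_n+47\kappa\rho)$.
\item[$(2)$] If $\kappa\rho\le1/300$, then $k\le g(n)-(n+1)$.
\end{enumerate}
\end{Cor}

\begin{proof}
We may assume that $k>n+1$. Put $c=8e^{32\kappa\rho}$ in case (1) and $c=8$ in case (2). In both cases $7e^{32\kappa\rho}\le c$. Taking $m=k(p-1)+1\le kp$ in \eqref{basic ineq}, we get $p^k\le(ckp)^{n+1}$, and hence
\[
2^{k-(n+1)}\le p^{k-(n+1)}\le(ck)^{n+1}.
\]
With $u=k/(n+1)$ and $\lambda=\log(2c(n+1))\ge5$, this reads $u\le\lambda+\log u$. Since $\log u\le u/2$ for $u\ge4$, it follows that $u\le2\lambda$, and then that $u\le\lambda+\log\lambda+1$. In case (1) we have $\lambda\le\lambda_n+47\kappa\rho$, and in case (2) we have $\lambda=\lambda_n$.
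\end{proof}

\begin{Thm}\label{betti}
Let $M$ be a complete Riemannian $n$-manifold with $\Ric\ge0$, and let $p$ be a prime. Then $b_1(M;\bbz_p)\le g(n)-(n+1)$, and
\[
b_1(M;\bbz_p)\le (n+1)\left(1+\frac{\log(7g(n))}{\log p}\right).
\]
Moreover, $b_1(M;\bbz_p)\le n$ whenever $p\ge7^n(n+2)^{n+1}$.
\end{Thm}

\begin{proof}
For every integer $k$ with $1\le k\le b_1(M;\bbz_p)$, there is a connected regular cover $X\to M$ with deck group $\bbz_p^k$. We apply the results above to $X$ with $\kappa=0$. The first bound is Corollary~\ref{rank} (2), and the second follows from it and from $p^k\le(7kp)^{n+1}$. If $b_1(M;\bbz_p)>n$, we take $k=n+1$ and $m=(n+2)(p-1)$ in \eqref{basic ineq}. This gives $p^{n+1}\le7^n(n+2)^{n+1}(p-1)^n$, so $p<7^n(n+2)^{n+1}$.
\end{proof}

\begin{Example}[Real Bott manifolds and tori]\label{example}
A real Bott manifold of dimension $n$ is a closed flat manifold with $b_1(M;\bbz_2)=n$, see \cite{LM}. The torus has $b_1(M;\bbz_p)=n$ for every $p$, so the bound $n$ in the last assertion of Theorem~\ref{betti} is sharp. For actions which are not free, larger ranks occur. The maps $x\mapsto-x$ and $x\mapsto x+\frac12$ generate a group $\bbz_2^2$ of isometries of $\bbr/\bbz$, so $\bbz_2^{2n}$ acts effectively on a flat $n$-torus.
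\end{Example}

\section{Nonnegative Ricci curvature}\label{sect4}

To pass from elementary abelian groups to arbitrary finite groups, we use the following theorem of Guralnick \cite{Gu} and Lucchini \cite{Lu}: \emph{if every Sylow subgroup of a finite group $G$ is generated by $k$ elements, then $d(G)\le k+1$.}

\begin{Lemma}\label{finite}
Let $X$ be a complete Riemannian $n$-manifold with $\Ric\ge-(n-1)\kappa^2$. Let $G$ be a finite group of isometries of $X$ such that $\dist(o,go)\le\rho$ for some point $o$ and all $g\in G$. If $\kappa\rho\le1/300$, then $d(G)\le g(n)-n$.
\end{Lemma}

\begin{proof}
Let $P$ be a Sylow $p$-subgroup of $G$. By Burnside's basis theorem, $P$ has $\bbz_p^{d(P)}$ as a quotient. Corollary~\ref{rank} (2), applied to $P$, gives $d(P)\le g(n)-(n+1)$. The lemma now follows from the theorem of Guralnick and Lucchini.
\end{proof}

Theorem~\ref{main1} is the case of the next theorem in which $X$ is the universal cover of $M$.

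\begin{Thm}\label{discrete}
Let $X$ be a complete Riemannian $n$-manifold with $\Ric\ge0$, and let $\Gamma$ be a finitely generated discrete group of isometries of $X$. Then $d(\Gamma)\le g(n)$.
\end{Thm}

\begin{proof}
Choose a point $o$ with trivial stabilizer. The translates of a small ball about $o$ are disjoint, so $\Gamma$ has polynomial growth of degree at most $n$ by volume comparison, as in \cite{Mi}. By Gromov's theorem \cite{G3}, $\Gamma$ has a torsion-free nilpotent normal subgroup $N$ of finite index. The Hirsch length of $N$ does not exceed its degree of growth \cite{Ba}, so $d(N)\le n$.

Being torsion-free and discrete, $N$ acts freely. Hence $X/N$ is a complete $n$-manifold with $\Ric\ge0$. The finite group $\Gamma/N$ acts on it by isometries, and the action is effective because the image of $o$ has trivial stabilizer. By Lemma~\ref{finite} with $\kappa=0$,
\[
d(\Gamma)\le d(N)+d(\Gamma/N)\le n+(g(n)-n)=g(n).\qedhere
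\]
\end{proof}

For almost nonnegative curvature we replace Gromov's theorem by the Margulis lemma of Kapovitch and Wilking \cite[Theorem 1]{KW}. It provides constants $\varepsilon(n)>0$ and $w(n)\in\mathbb{N}$ with the following property. If $M$ is a complete $n$-manifold with $\Ric\ge-(n-1)$, then the subgroup of $\pi_1(M,x)$ generated by the loops of length at most $\varepsilon(n)$ has a nilpotent subgroup of index at most $w(n)$, and this nilpotent subgroup has a subnormal series with at most $n$ factors, all cyclic.

\begin{Thm}\label{almost}
There is $\delta(n)>0$ with the following property. If $M$ is a complete Riemannian $n$-manifold with $\Ric\ge-(n-1)$ and $x\in M$, then the subgroup $\Gamma$ of $\pi_1(M,x)$ generated by the loops of length at most $\delta(n)$ satisfies $d(\Gamma)\le g(n)$. In particular, $d(\pi_1(M))\le g(n)$ if $\diam M<\delta(n)/2$.
\end{Thm}

\begin{proof}
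Put $\delta(n)=\min\{\varepsilon(n),1/(300\,w(n)!)\}$. Intersecting the nilpotent subgroup above with $\Gamma$ and taking the normal core, we obtain a normal subgroup $N$ of $\Gamma$ of index at most $w(n)!$. It inherits a series with at most $n$ cyclic factors, so $d(N)\le n$. The group $G=\Gamma/N$ acts freely on $\widetilde M/N$. Each of its elements is a product of at most $|G|$ generators, so it moves the base point by at most $w(n)!\,\delta(n)\le1/300$. Lemma~\ref{finite} gives $d(G)\le g(n)-n$, and hence $d(\Gamma)\le g(n)$. If $\diam M<\delta(n)/2$, then $\Gamma=\pi_1(M,x)$.
\end{proof}

\begin{Rmk}
The threshold $\delta(n)$ comes from \cite{KW} and is not effective. Theorem~\ref{almost} is the only result of this paper which relies on \cite{KW}.
\end{Rmk}

\section{Ricci curvature bounded below}\label{sect5}

In this section we prove the following theorem. It implies Theorem~\ref{main2}, because the fundamental group of a closed manifold of diameter at most $D$ is generated by the loops of length at most $2D+1$.

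\begin{Thm}\label{local}
There is an effectively computable absolute constant $C$ with the following property. Let $M$ be a complete Riemannian $n$-manifold with $\Ric\ge-(n-1)$, let $r\ge1$, and let $\Gamma$ be the subgroup of $\pi_1(M,x)$ generated by the loops of length at most $r$. Then $d(\Gamma)\le e^{Cnr}$.
\end{Thm}

A packing argument gives a subgroup of finite index in $\Gamma$ with few generators, so the problem is to bound the number of generators of a finite quotient of $\Gamma$. Corollary~\ref{rank} does not apply to it directly, since its orbits may be arbitrarily large. We deal with this first for elementary abelian groups and then for all finite groups. Below, $C_1,C_2$ denote effectively computable absolute constants.

\subsection{Elementary abelian groups}
Let $X$ be a complete $n$-manifold with $\Ric\ge-(n-1)$ and let $o\in X$. For a discrete group $\Gamma$ of isometries of $X$, put
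\[
S_r(\Gamma)=\{\gamma\in\Gamma\mid\dist(o,\gamma o)\le r\},\qquad \tau=\tau(n,r)=5^ne^{2(n-1)r}.
\]
The set $S_r(\Gamma)$ is finite and symmetric, and it contains the identity.

\begin{Lemma}\label{packing}
There is a set $T\subset\Gamma$ with $|T|\le\tau$ and
\[
S_r(\Gamma)S_r(\Gamma)\subset S_{2r}(\Gamma)\subset T\,S_r(\Gamma).
\]
\end{Lemma}

\begin{proof}
The first inclusion is the triangle inequality. Let $T$ be a maximal subset of $S_{2r}(\Gamma)$ such that the points $to$ $(t\in T)$ are at mutual distance greater than $r$. Maximality gives the second inclusion. The balls $B(to,r/2)$ are disjoint, have the same volume and lie in $B(o,5r/2)$, so $|T|\le\tau$ by \eqref{BG}.
\end{proof}

We shall use Sanders' form of the Bogolyubov--Ruzsa lemma \cite[Theorem~1.1]{Sa}. Write $jB$ for the $j$-fold sumset of a set $B$. \emph{If $B$ is a finite nonempty subset of an abelian group with $|2B|\le\tau|B|$, and $\ell=\lceil C_1(\log 2\tau)^7\rceil$, then $2B-2B$ contains a set
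\begin{equation}\label{progression}
Z=V_0+\{a_1v_1+\dots+a_\ell v_\ell\mid a_i\in\bbz,\ |a_i|\le N_i\}
\end{equation}
such that $V_0$ is a finite subgroup and $|Z|\ge e^{-\ell}|B|$.}

\begin{Prop}\label{abelian}
Let $V\cong\bbz_p^k$ be a group of isometries of $X$ which is generated by $S_r(V)$, where $r\ge1$. Then $k\le e^{C_2nr}$.
\end{Prop}

\begin{proof}
We write $V$ additively and put $B=S_r(V)$. Lemma~\ref{packing} gives $2B\subset T+B$, and so by induction
\begin{equation}\label{growth}
|jB|\le\tau^{j-1}|B|\qquad(j\ge1).
\end{equation}
Let $Z\subset 2B-2B=4B$ be as in \eqref{progression}, and let $W$ be the span of $Z$. Every element of $V_0\subset Z$ moves $o$ by at most $4r$. Applying Corollary~\ref{rank} (1) to $V_0$, we get
\[
\dim W\le\dim V_0+\ell\le2(n+1)(\lambda_n+188r)+\ell .
\]

It remains to bound $s=\dim V/W$, and we may assume that $s\ge\ell$. Since $B$ spans $V$, it contains $s$ elements which are linearly independent modulo $W$. The sums of $\ell$ distinct ones among them lie in different cosets of $W$, so the corresponding translates of $Z$ are disjoint subsets of $(\ell+4)B$. By \eqref{growth},
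\[
\Big(\frac{s}{\ell}\Big)^{\ell}\le\binom{s}{\ell}\le\frac{\tau^{\ell+3}|B|}{|Z|}\le\tau^{\ell+3}e^{\ell}.
\]
Thus $s\le e\ell\tau^4$. As $\log\tau=O(nr)$, the proposition follows.
\end{proof}

\subsection{Finite groups}
Let $L$ be a finite group with a unique minimal normal subgroup $N$. If $N$ is abelian, we assume that it has a complement $Q$ in $L$. In that case $Q$ acts faithfully and irreducibly on $N$, and we let $a$ be the dimension of $N$ over the field $\End_Q(N)$. The \emph{crown-based powers} of $L$ are the groups
\[
L_t=\{(l_1,\dots,l_t)\in L^t\mid l_1\equiv\dots\equiv l_t \bmod N\}\qquad(t\ge1).
\]
The following statement collects known results.

\begin{Lemma}\label{crown}
Let $m\ge2$, and let $G$ be a finite group with $d(G)>m$. Then $G$ has a quotient $L_t$ as above, where
\begin{enumerate}
\item[$(1)$] $t>(m-2)a$ if $N$ is abelian,
\item[$(2)$] $t>\frac12|N|^{m-2}$ if $N$ is not abelian.
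\end{enumerate}
\end{Lemma}

\begin{proof}
Take a smallest quotient of $G$ which needs more than $m$ generators. By the theorem of Dalla Volta and Lucchini \cite[Theorem~1.4]{DVL}, it has the form $L_t$. Since $L/N$ is a proper quotient of $L_t$ and $d(L)\le\max\{2,d(L/N)\}$ by \cite{LMe}, we have $d(L)\le m$. For such $m$, the values of $t$ with $d(L_t)\le m$ are determined in \cite[Theorem~2.7]{DVL}.

If $N$ is abelian, the condition is $t\le(m-\theta)a-b$. Here $\theta$ is $0$ or $1$ according as $Q$ is trivial or not, and $b$ is the dimension of $H^1(Q;N)$ over $\End_Q(N)$. We have $b<a$ by \cite{AG}, which gives (1).

If $N$ is not abelian, the condition is $t\le \pi|N|^m/\alpha$. Here $\pi$ is the conditional probability that $m$ elements generate $L$, given that they generate $L$ modulo $N$, and $\alpha$ is the number of automorphisms of $L$ which induce the identity on $L/N$. We have $\pi\ge1/2$ by \cite{DL}. To bound $\alpha$, write $N=S^j$ with $S$ simple. The automorphisms in question form a subgroup of $\Aut(N)$ whose image in $\Out(N)=\Out(S)\wr\mathrm{Sym}(j)$ centralizes $L/N$. Since $L/N$ permutes the $j$ factors transitively, its centralizer has order at most $j|\Out(S)|$. Moreover $|\Out(S)|\le|S|$, because $S$ is generated by two elements. Hence $\alpha\le j|S||N|\le|N|^2$, which gives (2).
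\end{proof}

\begin{Prop}\label{group}
Let $G$ be a finite group, $H$ a subgroup generated by $h$ elements, and $A$ a subset with $G=AH$. Let $R\ge0$ be an integer. Suppose that for every quotient $\bar G$ of $G$ and every elementary abelian subgroup $P$ of $\bar G$, the set $\bar A^{-1}\bar A\cap P$ generates a group of rank at most $R$, where $\bar A$ is the image of $A$. Then $d(G)\le h+R+4$.
\end{Prop}

\begin{proof}
Let $\bar G$ be a quotient of $G$, let $\bar H$ be the image of $H$, and let $P$ be an elementary abelian $p$-subgroup of $\bar G$. Since $|\bar A|\ge|\bar G|/|\bar H|$, some left coset of $P$ contains at least $|P|/|\bar H|$ elements of $\bar A$. Hence $|\bar A^{-1}\bar A\cap P|\ge|P|/|\bar H|$, and the hypothesis gives
\begin{equation}\label{density}
|P|\le p^R|\bar H|.
\end{equation}
Put $m=h+R+4$, suppose that $d(G)>m$, and let $L_t$ be the quotient given by Lemma~\ref{crown}. We shall find a quotient of $L_t$ in which \eqref{density} fails.

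Suppose first that $N$ is an abelian $p$-group, so that $L_t=N^t\rtimes Q$. Let $W$ be the $Q$-submodule of $N^t$ generated by the $N^t$-components of the $h$ generators of $H$. The image of $\bbz_p[Q]$ in $\End(N)$ is isomorphic to $N^a$ as a module, so a cyclic submodule of $N^t$ has length at most $a$. Therefore $N^t/W\cong N^{t'}$ with
\[
t'\ge t-ha>(R+2)a.
\]
In $\bar G=N^{t'}\rtimes Q$, the group $\bar H$ lies in $Q$, and $|Q|\le|N|^a$. For $P=N^{t'}$ we get $|P|/|\bar H|\ge|N|^{t'-a}>p^R$, contrary to \eqref{density}.

Suppose next that $N$ is not abelian. In each of the $t$ coordinates, the $h$ generators of $H$ give an $h$-tuple in $L$, and all these tuples agree modulo $N$. So at most $|N|^h$ different tuples occur, and the same tuple occurs in $t'$ coordinates, where
\[
t'\ge t/|N|^h>\tfrac12|N|^{R+2}.
\]
Let $\bar G=L_{t'}$ be the projection to these coordinates. Then $\bar H$ lies in the diagonal copy of $L$. Since $L$ embeds in $\Aut(N)$ and $|N|\ge60$, we have $\log|\bar H|\le\log|L|\le(\log|N|)^2\le|N|$. Choose a subgroup of prime order $p$ in $N$, and let $P\cong\bbz_p^{t'}$ be its $t'$-th power in $N^{t'}$. Then \eqref{density} gives $t'\le R+|N|$, which is less than $\frac12|N|^{R+2}$. This is again a contradiction.
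\end{proof}

\subsection{Fundamental groups}
It remains to put the two propositions together.

\begin{proof}[Proof of Theorem~\ref{local}]
Let $\Gamma$ act on the universal cover $X$ of $M$, let $o$ be the base point over $x$, and write $S_r=S_r(\Gamma)$. Then $S_r$ generates $\Gamma$. Let $T$ be as in Lemma~\ref{packing}, and let $H$ be the subgroup generated by $T$. We have $HS_rS_r\subset HTS_r=HS_r$, so $\Gamma=HS_r$. Taking inverses,
\[
\Gamma=S_rH .
\]
In particular $H$ has finite index. Let $G$ be the quotient of $\Gamma$ by the normal core of $H$. It is a finite group, and $\Gamma$ is generated by $T$ together with lifts of generators of $G$. Thus $d(\Gamma)\le\tau+d(G)$.

We apply Proposition~\ref{group} to $G$ and the images of $H$ and $S_r$. To check the hypothesis, let $f\colon\Gamma\to\bar G$ be the map onto a quotient of $G$, and let $P$ be an elementary abelian subgroup of $\bar G$. Let $V$ be the subgroup generated by $f(S_{2r})\cap P$. It contains $f(S_r)^{-1}f(S_r)\cap P$. The group $V$ acts freely by isometries on the complete manifold $X/\ker f$, and it is generated by elements which move the image of $o$ by at most $2r$. By Proposition~\ref{abelian}, its rank is at most $R=\lfloor e^{2C_2nr}\rfloor$.

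Hence $d(G)\le\tau+R+4$, and
\[
d(\Gamma)\le 2\cdot5^ne^{2(n-1)r}+e^{2C_2nr}+4\le e^{Cnr}
\]
for a suitable absolute constant $C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} U. Abresch, \emph{Lower curvature bounds, Toponogov's theorem, and bounded topology. II}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{20} (1987), 475--502.

\bibitem{AG} M. Aschbacher and R. Guralnick, \emph{Some applications of the first cohomology group}, J. Algebra \textbf{90} (1984), 446--460.

\bibitem{Ba} H. Bass, \emph{The degree of polynomial growth of finitely generated nilpotent groups}, Proc. London Math. Soc. (3) \textbf{25} (1972), 603--614.

\bibitem{Be} I. Belegradek, \emph{Iterated circle bundles and infranilmanifolds}, Osaka J. Math. \textbf{57} (2020), 165--168.

\bibitem{BNS} E. Bru\`e, A. Naber and D. Semola, \emph{Fundamental groups and the Milnor conjecture}, Ann. of Math. (2) \textbf{201} (2025), 225--289.

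\bibitem{CC} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. (2) \textbf{144} (1996), 189--237.

\bibitem{DVL} F. Dalla Volta and A. Lucchini, \emph{Finite groups that need more generators than any proper quotient}, J. Austral. Math. Soc. Ser. A \textbf{64} (1998), 82--91.

\bibitem{DL} E. Detomi and A. Lucchini, \emph{Probabilistic generation of finite groups with a unique minimal normal subgroup}, J. London Math. Soc. (2) \textbf{87} (2013), 689--706.

\bibitem{G1} M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. \textbf{13} (1978), 231--241.

\bibitem{G2} M. Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. \textbf{56} (1981), 179--195.

\bibitem{G3} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{53} (1981), 53--73.

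\bibitem{G4} M. Gromov, \emph{Metric Structures for Riemannian and Non-Riemannian Spaces}, Progr. Math. \textbf{152}, Birkh\"auser, Boston, 1999.

\bibitem{Gu} R. Guralnick, \emph{On the number of generators of a finite group}, Arch. Math. \textbf{53} (1989), 521--523.

\bibitem{Iv} S. Ivanov, answer to A. Petrunin's question \emph{Diameter of $m$-fold cover}, MathOverflow.

\bibitem{KW} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem{LM} J. B. Lee and M. Masuda, \emph{Topology of iterated $S^1$-bundles}, arXiv:1108.0293.

\bibitem{Lu} A. Lucchini, \emph{A bound on the number of generators of a finite group}, Arch. Math. \textbf{53} (1989), 313--317.

\bibitem{LMe} A. Lucchini and F. Menegazzo, \emph{Generators for finite groups with a unique minimal normal subgroup}, Rend. Sem. Mat. Univ. Padova \textbf{98} (1997), 173--191.

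\bibitem{Mi} J. Milnor, \emph{A note on curvature and fundamental group}, J. Differential Geom. \textbf{2} (1968), 1--7.

\bibitem{Oh} S. Ohta, \emph{On the measure contraction property of metric measure spaces}, Comment. Math. Helv. \textbf{82} (2007), 805--828.

\bibitem{Ol} J. E. Olson, \emph{A combinatorial problem on finite abelian groups. I}, J. Number Theory \textbf{1} (1969), 8--10.

\bibitem{Sa} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE \textbf{5} (2012), 627--655.

\bibitem{VB} K. VandeBogert, \emph{Carlsson's conjecture and the generalized total rank conjecture in characteristic two}, arXiv:2607.22844.

\end{thebibliography}

\end{document}
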